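\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\Prob}{\textnormal{Prob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\title[Rational points on solvable covers]{On the distribution of the rational points on solvable covers over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

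\begin{document}

\begin{abstract}
Let $G$ be a finite solvable group and let $q$ be any prime power coprime to $|G|$. We consider the $G$-covers of $\Pp^1_{\Ff_q}$ with a prescribed number of branch points in each conjugacy class, and let these numbers grow at comparable rates. We prove an asymptotic formula for the number of such covers, and show that the number of rational points on a random one converges in law to a sum of $q+1$ explicit i.i.d.\ random variables. The field need not contain roots of unity and, in contrast with the results that rest on homological stability, it need not be large.
\end{abstract}

\maketitle

\section{Introduction}

By the Hasse--Weil bound, a smooth projective curve $C$ of genus $g$ over $\Ff_q$ has $q+1+O(g\sqrt q)$ rational points. When $q$ is fixed and $g$ is large this says little, and one asks instead how $\#C(\Ff_q)$ varies in a family of covers of $\Pp^1$.

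The answer for hyperelliptic curves, due to Kurlberg and Rudnick \cite{KR}, is that the fibers over the $q+1$ rational points behave independently. Kummer theory extends this to cyclic and abelian covers of exponent dividing $q-1$ \cite{BDFL,BDFKLOW,Mei}. Bary-Soroker and Meisner \cite{BM} dispensed with the roots of unity for cyclic covers of prime degree by using class field theory, and Wood \cite{Wood12} treated trigonal curves by using binary cubic forms. Each of these proofs starts from a parametrization of the covers. For a general group there is none, and even counting the covers is a form of Malle's conjecture.

Let $G\ne1$ be a finite group of order coprime to $q$, and fix a primitive $|G|$-th root of unity in $\bar\Ff_q$. Each geometric branch point of a $G$-cover then has an inertia generator, well defined up to conjugacy. The \textbf{type} of the cover is the vector $\n=(n_c)$, where $n_c$ is the number of branch points belonging to the nontrivial conjugacy class $c$. We always assume that $n_{c^q}=n_c$, as is the case for covers defined over $\Ff_q$. Put $n=\sum_c n_c$ and
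\[
\Hh_{\n,G}=\{\text{geometrically connected $G$-covers $C\to\Pp^1_{\Ff_q}$ of type $\n$}\}/\cong.
\]
These curves have genus $g$ given by $2g-2=|G|\bigl(-2+\sum_c n_c(1-1/\ord c)\bigr)$. We call $\n$ \textbf{$\delta$-balanced} if $n_c\ge\delta n$ for all $c$. For cyclic groups, ensembles of fixed type go back to \cite{BDFL}. For general groups they are the function field version of Gundlach's count by multiple invariants \cite{Gun}.

The strongest known results for nonabelian groups are topological. Building on \cite{EVW}, Landesman and Levy \cite{LL1,LL2} proved homological stability for Hurwitz spaces and deduced the order of magnitude in Malle's conjecture, and Santens \cite{San} found the leading constant. These theorems require $q$ to be large in terms of $G$, since $\sqrt q$ has to beat the exponential growth of the Betti numbers. Methods that do not depend on the size of the constant field have given asymptotic formulas for abelian groups \cite{Wri}, for degree at most five \cite{BSW}, and for special nilpotent and imprimitive groups; see \cite{KP,ALOWW} for the latter over number fields.

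Our main result covers all solvable groups and all $q$ coprime to $|G|$. Let $\F_\n$ be the set of possible branch loci, that is, of Frobenius-equivariant families of disjoint subsets of $\Pp^1(\bar\Ff_q)$ of sizes $n_c$. Let $h(\n)$ be the number of geometric components, fixed by Frobenius, of the Hurwitz space of connected $G$-covers of type $\n$. If $h(\n)=0$, then $\Hh_{\n,G}$ is empty.

\begin{thm}\label{thm:main}
Let $G\neq 1$ be a finite solvable group, let $q$ be a prime power coprime to $|G|$, and let $\delta>0$. As $n\to\infty$ through $\delta$-balanced types,
\begin{equation}\label{eq:count}
|\Hh_{\n,G}|=\bigl(h(\n)\,|Z(G)|+o(1)\bigr)\,|\F_\n|.
\end{equation}
If moreover $h(\n)\neq0$ and $C$ is uniformly distributed in $\Hh_{\n,G}$, then
\begin{equation}\label{eq:law}
\Prob\bigl(\#C(\Ff_q)=m\bigr)=\Prob\Bigl(\sum_{j=1}^{q+1}\xi_j=m\Bigr)+o(1).
\end{equation}
The $\xi_j$ are i.i.d.\ with
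\[
\Prob(\xi_j=|G|)=\frac{q}{|G|(q+r)},\qquad
\Prob\Bigl(\xi_j=\frac{|G|}{e}\Bigr)=\frac{e\,m_e}{|G|(q+r)}\quad(1<e\mid q-1),
\]
and $\xi_j=0$ otherwise. Here $m_e$ is the number of elements of $G$ of order $e$, and $r$ is the number of nontrivial classes $c$ with $c^q=c$.
\end{thm}

We have $|\F_\n|\sim\kappa q^n$ for a constant $\kappa>0$. The number $h(\n)$ is bounded, and is computed by the lifting invariant \cite{Wood21}. For example, it is positive when all the $n_c$ are large multiples of $|G|$.

The variable $\xi_j$ describes the fiber over one rational point, when the local cover is drawn according to its mass and ramification is penalized by $1/q$. For $G=\Z/\ell\Z$ we have $r=\ell-1$ or $r=0$, and we get the variables of \cite{BDFKLOW} and of \cite{BM}, respectively. We prove that the local covers themselves are independent (Proposition~\ref{prop:final}), so the distribution of points on each quotient of $C$ follows as well.

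The theorem has three limitations. We give no rate of convergence. We say nothing about nonsolvable groups. Finally, we do not treat unbalanced types, which may dominate when only the genus is fixed; for dihedral groups their count contains the Cohen--Lenstra problem for small $q$.

We now describe the proof. The number of covers with a given branch locus is the trace of Frobenius on a local system of exponentially large rank (Section~\ref{sec:classify}). We never estimate its cohomology. Instead we climb a chief series of $G$, and average at each step over branch points whose inertia lies in one chief factor. The main point is that, once the lower factors have been averaged out, the twists of the current branch points around one another generate a nilpotent group of bounded class (Section~\ref{sec:move}). A bounded number of applications of the Cauchy--Schwarz inequality then reduces the average to the Riemann Hypothesis for curves (Section~\ref{sec:cancel}). The exponential saving is small, but it suffices because the traces themselves are subexponential (Section~\ref{sec:mult}). We assemble the count in Section~\ref{sec:count} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

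Several ideas are borrowed. The manipulation of branch cycles follows Conway and Parker \cite[Appendix]{FV}. Cancellation between linked primes is familiar from \cite{FK}, and its multilinear form from Smith \cite{Smi}. The Frattini argument is a standard step toward Shafarevich's theorem. The auxiliary polynomial in Section~\ref{sec:mult} combines the harmonic sum in the Green--Griffiths--Demailly theory of jet differentials \cite{Dem} with Roth's method. A related count of independent Hasse derivatives appears in \cite{BBCL}.

\section{Classifying the Covers}\label{sec:classify}

\subsection{Configuration Space Preliminaries}

Let $U\subseteq\Aa^1_{\Ff_q}$ be open and nonempty, and let $X$ be a finite set with a permutation $\pi$. A subset of $X$ is \textbf{stable} if it is a union of cycles. Let $\B(U,X)$ be the form of the ordered configuration space whose $\Ff_q$-points are the injections $b\colon X\to U(\bar\Ff_q)$ with $b(\pi x)=b(x)^q$. There are at most $q^{|X|}$ of them. To \textbf{freeze} a stable set $E$ is to restrict to the fibers over the rational points $b$ of $\B(U,E)$. These fibers are the spaces $\B(U\setminus b(E),X\setminus E)$.

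A \textbf{system} on $\B(U,X)$ is a complex representation $\Ll$, with finite image, of its tame arithmetic fundamental group. Put
\[
S(\Ll)=\sum_{b\in\B(U,X)(\Ff_q)}\tr(\mathrm{Frob}_b\mid\Ll).
\]
Let $\|\Ll\|$ be the largest absolute value of a Galois conjugate of $\tr(\sigma\mid\Ll)$, where $\sigma$ runs over \emph{all} elements of degree one of the fundamental group. This norm is submultiplicative under tensor products. It does not increase under freezing. By averaging, it does not increase when we take invariants under a normal subgroup contained in the geometric monodromy.

The space $\B(U,X)_{\bar\Ff_q}$ lifts to characteristic zero together with a smooth normal crossings compactification, and so do the fibers of its forgetful maps. By specialization of the tame fundamental group \cite[Exp.~XIII]{SGA1}, the geometric monodromy of a system is a quotient of the topological pure braid group $\Pi$ of the points $X$ in a sphere with the same number of punctures as $U$. This is compatible with forgetful maps and with inertia along the diagonals. We use the letter $U$ for this surface too.

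For $Y\subseteq X$ we use two normal subgroups of $\Pi$.
\begin{itemize}
\item $\Pi_Y$ is the kernel of forgetting $Y$. It is the fundamental group of the fiber in which only $Y$ moves, and is generated by the $\Pi_y$ with $y\in Y$.
\item $T_Y\subseteq\Pi_Y$ is generated by the full twists of discs that contain two points of $Y$ and no other puncture. These are the meridians of the diagonals.
\end{itemize}
If $Y$ is stable, their images are normal in the arithmetic monodromy. We write $\gamma_1T=T$ and $\gamma_{s+1}T=[\gamma_sT,T]$.

The group $T_X$ is the kernel of $\Pi\to\pi_1(U)^X$. Hence it is the fundamental group of the complement of the lifted diagonals in $\tilde U^X$, where $\tilde U$ is the universal cover. So $T_X^{\rm ab}$ is generated by classes $t(\tilde x,\tilde y)$, one for each pair of lifts of two distinct points of $X$, up to simultaneous translation. Moreover,
\begin{equation}\label{eq:meridian}
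\text{conjugation by $\Pi_z$ fixes $t(\tilde x,\tilde y)$ whenever $z\neq x,y$.}
\end{equation}

\subsection{Parametrization}\label{sec:param}

A \textbf{framing} of a $G$-cover at $v\in\Pp^1(\Ff_q)$ is a point of the cover with values in $\bar\Ff_q((t_v^{1/|G|}))$, where $t_v$ is a fixed local parameter. There are $|G|$ framings. If the cover is defined over $\Ff_q$, then inertia and the Frobenius on coefficients move the framing by elements $\tau_v,f_v\in G$ with
\[
f_v\tau_vf_v^{-1}=\tau_v^q.
\]
Fix such pairs $\lambda=(\tau_v,f_v)_{v\in\Pp^1(\Ff_q)}$. Let $N(\lambda)$ be the number of isomorphism classes of covers in $\Hh_{\n,G}$, framed at all rational points, that give rise to $\lambda$.

Put $U_0=\Pp^1\setminus\Pp^1(\Ff_q)$ and $X=\bigsqcup_cX(c)$, where $|X(c)|=n_c-\#\{v:\tau_v\in c\}$. Let $\pi$ be a permutation of $X$ that permutes the sets $X(c)$ as Frobenius permutes the inertia classes. The connected framed covers with inertia $\tau_v$ at $v$, and inertia in $c$ at the points of $X(c)$, form a finite \'etale cover $\Omega$ of $\B(U_0,X)$. It lifts to characteristic zero \cite{RW}, and so it is tame by Abhyankar's lemma. We twist its Frobenius by the action of the $f_v$ on the framings. Framed covers have no automorphisms, so the rational points of $\Omega$ are the covers counted by $N(\lambda)$ together with a labeling of the branch points compatible with $\pi$. There are $\prod_c|X(c)|!$ labelings of each cover, and equally many $\pi$. Therefore
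\begin{equation}\label{eq:param}
N(\lambda)=\mathbb E_\pi\,S(\C[\Omega]).
\end{equation}

We also write $\Omega$ for a geometric fiber, and view its elements as topological covers. Given disjoint arcs from $\infty$ to the other punctures, a cover is described by the tuple of its monodromies along these arcs, which we call its \textbf{entries}, and by its framings at the finite rational points. The entries generate $G$.

\section{Covers with a Given Branch Locus}\label{sec:mult}

This section is auxiliary, and its notation is local to it. Only Corollary~\ref{cor:mult} is used later.

\subsection{Polynomial Equations}

\begin{prop}\label{prop:eq}
Fix $q$, $r$, $r'$ and $D\geq1$. Let $\Phi$ consist of $r'$ polynomials in $\Ff_q[t][Y_1,\dots,Y_r]$, of degree at most $D$ in $Y$ and at most $d\ge2$ in $t$. Consider the solutions $y\in\Ff_q[t]^r$ of $\Phi(y)=0$ with $\deg y\le d$ and
\[
\dim_{\Ff_q}\{v\in\Ff_q[t]^r:\deg v\le d,\ \Phi'(y)v=0\}\le e.
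\]
Their number is at most $q^{e+O(d/\sqrt{\log d})}$.
\end{prop}

\begin{proof}
We may assume that $d$ is large and $e\le r(d+1)$. Put $\mu=\lceil d/\sqrt{\log d}\,\rceil$ and $k=\lfloor d^{1/3}\rfloor$.

\emph{Step 1: Removing the kernel.}
The kernel vectors of degree at most $d+\mu$ form a space of dimension at most $e+r\mu$. Let $\mathfrak m$ be a prime of degree $e+r\mu+1$. No nonzero $v$ in this space is divisible by $\mathfrak m$, as otherwise the multiples of $v/\mathfrak m$ would be too numerous. Hence a random linear form $c$ modulo $\mathfrak m$ is injective on this space with probability at least $1/2$. Choose $c$ that works for at least half of the solutions. At the cost of a factor $q^{e+r\mu+1}$, fix the residue $\varrho$ of $c\cdot y$. Adjoin a new unknown and the equation $c\cdot Y=\varrho+\mathfrak mY_{r+1}$.

We keep the notation $\Phi$ and $r$ for the new system, which has degree $O(d)$ in $t$. It remains to show that at most $q^{O(\mu)}$ solutions of degree at most $d$ are such that $M=\Phi'(y)$ has no nonzero kernel vector of degree at most $d+\mu$.

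\emph{Step 2: Two systems of coordinates.}
Given such a $y$, choose $E\in\mathrm{GL}_r(\Ff_q[t])$ that column-reduces the matrix $\binom{I}{t^{d+\mu+1}M}$. The reduced columns have degrees $e_a$ with $d+\mu<e_a\ll d$, and their leading coefficients are independent. After dividing them by $t^{e_a}$, we thus have a left inverse over $\Ff_q[[1/t]]$. Truncating it gives
\[
E^{-1}=V+t^{-u}SM,\qquad \deg V\le-d-\mu,
\]
where $u\ll d$ does not depend on $y$ and $S$ is a polynomial matrix. Let $z$ be the list of the entries of $y$, $E$ and $S$. It has $O(1)$ members, of degree at most $C_1d$ for a constant $C_1$.

Let $y_j$ be the $j$-th Hasse derivative of $y$, and put $x_j=E^{-1}y_j\in\Ff_q[t]^r$ for $1\le j<k$. Let $G_j(Y_0,\dots,Y_{j-1})$ be the coefficient of $\theta^j$ in $\Phi(t+\theta,\sum_{i<j}Y_i\theta^i)$. Then $My_j+G_j(y_0,\dots,y_{j-1})=0$, so
\begin{equation}\label{eq:tilde}
\tilde x_j:=x_j+t^{-u}S\,G_j(y,Ex_1,\dots,Ex_{j-1})
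\end{equation}
equals $Vy_j$ and has degree at most $-\mu$.

Regard the entries of $z,x_1,\dots,x_{k-1}$, in this order, as the values of indeterminates $T_1,\dots,T_m$, with $m\ll k$. Formula \eqref{eq:tilde} defines a unitriangular change of variables $T\mapsto\tilde T$ over $\Ff_q(t)$, which fixes the $z$-variables and does not depend on $y$. Give the $z$-variables weight $1$, and the $x_j$-variables weight $(D+1)(2j-1)$. A monomial in the correction term of \eqref{eq:tilde} has at most $D+1$ factors from $z$. Its other factors come from $x_{j_1},x_{j_2},\dots$ with $j_a<j$ and $\sum j_a\le j$. So the change of variables does not increase weights, and it has determinant $1$ on the polynomials of weight at most $W$, for every $W$.

\emph{Step 3: Auxiliary polynomials.}
Let $w_i$ be the weight of $T_i$, and take $W=10(m+1)\sum w_i\ll k^3$. Let $\alpha$ run over the exponents of the monomials of weight at most $W$. The unit cubes based at these $\alpha$ cover the simplex $\{\sum w_i\alpha_i\le W\}$ and lie in its dilate by $1+1/(10m+10)$. If $I$ is $W/(m+1)$ times the volume of this simplex, it follows that
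\[
\sum_\alpha1\le I,\qquad \frac{I}{2w_i}\le\sum_\alpha\alpha_i\le\frac{2I}{w_i}.
\]
Call a set $J$ of $x$-variables \emph{heavy} if $\sum_{i\in J}1/w_i\ge C_2d/\mu$. Write $\alpha(J)$ and $\alpha(z)$ for the degree of $T^\alpha$ in $J$ and in the $z$-variables. If $C_2$ is a large constant and $J$ is heavy, the numbers
\[
\delta_\alpha=\mu\,\alpha(J)-C_1d\,\alpha(z)-1
\]
have positive sum. By Minkowski's theorem over $\Ff_q[t]$, there is a nonzero $P_J\in\Ff_q[t][T]$ of weight at most $W$ whose coefficient of $\tilde T^\alpha$ has degree at most $\delta_\alpha$ for every $\alpha$.

Expand $P_J$ in a Taylor series at the point $\zeta=(z,x_1,\dots,x_{k-1})$ attached to $y$. Let $\beta$ be the lexicographically least exponent that occurs. Its coefficient is a nonzero element of $\Ff_q[t]$. Both $\beta$ and this coefficient are unchanged by a unitriangular change of variables. If $\beta$ vanished on $J$, then computing in the variables $\tilde T$ would bound the degree of the coefficient by
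\[
\max_\alpha\bigl(\delta_\alpha+C_1d\,\alpha(z)-\mu\,\alpha(J)\bigr)<0.
\]
So $\beta_i>0$ for some $i\in J$.

\emph{Step 4: Counting.}
Call $i$ \emph{bound} for $y$ if $\beta_i>0$ for one of the polynomials $P_J$, and \emph{free} otherwise. By Step 3, the free $x$-variables do not form a heavy set. If $i$ is bound, then some $H_i\in\Ff_q[t][T_1,\dots,T_i]$ satisfies
\begin{equation}\label{eq:bound}
H_i(\zeta_1,\dots,\zeta_i)=0,\qquad H_i(\zeta_1,\dots,\zeta_{i-1},T_i)\ne0.
\end{equation}
Indeed, take the Hasse derivative of $P_J$ of order $(\beta_1,\dots,\beta_{i-1})$, and then the coefficient of a suitable monomial in $T_{i+1},\dots,T_m$. There are $\exp(O(k^2\log k))=q^{O(\mu)}$ choices for the set of bound indices and for all the $H_i$. We fix them.

For a power $Q$ of the characteristic, let $a(Q)$ be the number of free variables among $x_1,\dots,x_{Q-1}$. Then $\sum_{Q\le k}a(Q)/Q\ll d/\mu$. So some $Q\in[\sqrt k,k]$ has $a(Q)\ll Q/\sqrt{\log d}$. By \eqref{eq:bound} and B\'ezout's inequality, $(z,x_1,\dots,x_{Q-1})$ lies on a fixed variety over $\overline{\Ff_q(t)}$ of dimension $O(Q/\sqrt{\log d})$ and total degree $W^{O(k)}$.

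Write $y=\sum_{a<Q}t^a\eta_a$ with $\eta_a\in\Ff_q[t^Q]^r$. For $j<Q$ we have $y_j=\sum_a\binom ajt^{a-j}\eta_a$, so the $\eta_a$ are linear combinations of $y,Ex_1,\dots,Ex_{Q-1}$. Hence $(\eta_a)$ lies on a variety with the same bounds for its dimension and degree. Its coordinates lie in a set $\Lambda$ with $|\Lambda|\le q^{d/Q+1}$. A variety of dimension $\rho$ and total degree $\Delta$ has at most $\Delta|\Lambda|^\rho$ points with coordinates in $\Lambda$. This leaves $q^{O(\mu)}$ solutions.
\end{proof}

\subsection{Application to Covers}

\begin{cor}\label{cor:mult}
Let $\Gamma$ be a finite group of order coprime to $q$, and let $\Delta\in\Ff_q[t]$ be square-free of degree at most $d$, where $d\ge2$. The number of $\Gamma$-torsors over $\Aa^1_{\Ff_q}\setminus\{\Delta=0\}$ is at most $\exp(O_{\Gamma,q}(d/\sqrt{\log d}))$.
\end{cor}

\begin{proof}
Let $\varphi\colon C\to\Pp^1$ be the smooth completion of a torsor. Then $\E=\varphi_*\mathcal O_C$ is a sum of line bundles $\mathcal O(-e_i)$ with $0\le e_i\ll d$. There are $d^{O(1)}$ choices for $\E$, and we fix one. Put $e=\dim\operatorname{End}\E$.

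Take as unknowns the matrices of the multiplication, the unit and the $\Gamma$-action on $\E$, and one more matrix $B$. Take as equations the axioms of a commutative $\Gamma$-algebra, and the condition that $B$ times the Gram matrix of the trace form equals $\Delta I$. By tameness, every torsor gives a polynomial solution of degree at most some $d'\ll d$. A sharper bound $\deg y_i\le d_i$, as required by $\E$, is imposed by adjoining the unknown $t^{d'-d_i}y_i$. Each torsor gives at least $|\operatorname{Aut}\E|/|\Gamma|\gg q^e$ solutions. By Proposition~\ref{prop:eq}, it suffices to bound the dimension of the kernel of the Jacobian at these solutions by $e+|\Gamma|^2$.

A kernel vector is a first order deformation of the $\Gamma$-algebra $\E$ in which $\Delta$ still kills the cokernel of the trace form over $\Aa^1$. The generic fiber is \'etale, so the deformation is trivialized by $1+\varepsilon\phi$ for a unique rational endomorphism $\phi$ of $\E$. This $\phi$ determines the vector, and it is regular away from the branch points.

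At a branch point with local parameter $s$, the completed algebra is induced from $\bar\Ff_q[[s]][x]/(x^a-s)$. Lifting $x$ to an eigenvector of inertia, we may write the deformation as $x^a=s+\varepsilon f(s)$. It is trivialized by $x\map\linebreak[0]sto x(1+\varepsilon f/(as))$. So $\phi$ has at most a simple pole, and none if $s\mid f$. At a finite branch point the trace condition says that $s+\varepsilon f$ divides $s$, whence $s\mid f$. Thus $\phi\in H^0(\mathcal End(\E)(\infty))$, which has dimension at most $e+|\Gamma|^2$.
\end{proof}

\section{Moving the Branch Points}\label{sec:move}

We return to the setting of Section~\ref{sec:param}, with $n$ large. Fix a chief series $G=G_0\supset G_1\supset\dots\supset G_k=1$. The factor $A_i=G_{i-1}/G_i$ is an elementary abelian $\ell_i$-group, on which $G/G_{i-1}$ acts irreducibly. Choose a class of elements of $\ell_i$-power order in $G_{i-1}\setminus G_i$, and let $X_i$ be the union of the $X(c)$ over its Frobenius orbit. Write $X_{>i}=\bigcup_{j>i}X_j$, and similarly $X_{\ge i}$. The classes occurring in $X_{>i}$ generate $G_i$.

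\subsection{Reservoirs}

Fix $0\le i\le k$ and put $N=G_i$. A \textbf{reservoir} of level $i$ is a set $R\subseteq X_{>i}$ that contains at least $C_0$ points of each class occurring in $X_{>i}$. Here $C_0$ is sufficiently large in terms of $|G|$. Write $\omega\approx_R\omega'$ if two framed covers are connected by a continuous motion of the points of $R$, regarded as unlabeled. We use the same words when the configuration is enlarged by further points of these classes.

The \textbf{shadow} of a cover is the tuple of the $N$-conjugacy classes of its entries. Intrinsically, the shadow of $C$ is the cover $C/N$, framed at $\infty$, together with the $N$-class of the inertia generators above each point of $C/N$. So the shadows form a finite \'etale quotient of $\Omega$. The relation $\approx_R$ preserves the shadow at all punctures outside $R$.

A \textbf{packet} is a disc whose only punctures are $|G|$ points of $R$, and over which the cover is given by a constant tuple $(g,\dots,g)$. Its boundary monodromy is trivial. So it can be deleted, or carried along any path, without affecting the rest of the cover. Carrying it around a loop conjugates $g$ by the monodromy of the loop. The packet is \textbf{spare} if the cover stays connected when it is deleted, and then $g$ may be replaced by any conjugate.

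Among any $w=|G|(|G|+1)$ points of $R$, some $|G|+1$ have the same entry. A neighborhood of the arcs to $|G|$ of them is a spare packet. We can therefore assemble, anywhere on the surface, a \textbf{cluster} of boundedly many points of $R$ with any prescribed boundary monodromy $m\in N$. To do so, write $m$ as a product of elements of the available classes, bring up a spare packet for each factor, and take one point from each packet. Carrying the cluster around a puncture or a packet conjugates the latter by $m$, and conjugates the cluster by the monodromy around the latter. In particular, each entry outside $R$ can be moved freely within its $N$-class.

\begin{lem}\label{lem:res}
Let $R$ be a reservoir of level $i$.
\begin{enumerate}
\item The $\approx_R$-classes in $\Omega$ are the $\Pi_R$-orbits.
\item The covers with a given shadow lie in $O_{G,q}(1)$ classes.
\item Deleting a spare packet of a given conjugacy class is well defined on $\approx_R$-classes.
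\item If $\omega\approx_{X_{>i}}\omega'$ and the two covers have the same shadow, then $\omega\approx_R\omega'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Carry a spare packet next to another point $x\in R$ of its class, in such a way that the entries agree. Exchanging $x$ with a point of the packet does not change the cover. These transpositions generate all class-preserving permutations of $R$, which are therefore realized by the stabilizer of the cover.

(2) Move the entries outside $R$ to fixed representatives of their $N$-classes, and list the points of $R$ last. Repeatedly extract a spare packet, conjugate it to a fixed element of its class, and set it aside. We stop with fewer than $w$ points of each class. The cover is now determined by their entries and by the framings.

(3) Let $B$ and $B'$ be disjoint packets of the given class whose simultaneous deletion leaves a connected cover. Deleting $B$ and deleting $B'$ give equivalent results, since the remaining packet can be carried to the place of the other and conjugated as needed.

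Given a system of arcs, a \emph{window} is an interval of consecutive arcs containing exactly $w$ points of $R$ of the given class. Each window yields a packet as above, and the preceding remark applies to packets from disjoint windows. Any two windows are disjoint from a third. So all windows give equivalent results. Any two systems of arcs are connected by elementary Hurwitz moves, and each such move leaves some window untouched. So the result does not depend on the system. Finally, any spare packet occupies the first $|G|$ arcs of some system, and we compare it with a window disjoint from these arcs.

(4) By induction we may replace $X_{>i}$ by $R\cup\{x\}$. Arrange that $x$ has the same entry $g$ in both covers, and carry a spare packet with entry $g$ next to it. Then $x$ and $|G|-1$ points of this packet form a spare packet $B$, in the same position in both covers. By (3), the covers with $B$ deleted are connected by a motion, which we may take to avoid $B$. This motion does not affect the quotient by $N$. So it carries $\omega$ to a cover that agrees with $\omega'$, except that $B$ is conjugated by an element of $N$. Undo this by carrying a cluster around $B$. The cluster is unchanged, since $B$ has trivial boundary monodromy, and it can be returned to its place.
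\end{proof}

\begin{defn}
Let $\Omega_i$ be the quotient of $\Omega$ in which two covers are identified if they have the same shadow of level $i$ and lie in the same $\Pi_{X_{>i}}$-orbit.
\end{defn}

We obtain a tower $\Omega=\Omega_k\to\Omega_{k-1}\to\dots\to\Omega_0$ of finite \'etale covers of $\B(U_0,X)$. By Lemma~\ref{lem:res},
\begin{equation}\label{eq:inv}
\C[\Omega]^{\Pi_R}\subseteq\C[\Omega_i]\quad\text{for every reservoir $R$ of level $i$.}
\end{equation}
There are two disjoint reservoirs, and hence
\begin{equation}\label{eq:embed}
\Omega_i\hookrightarrow\prod_R\Omega/\Pi_R.
\end{equation}
For suitable arcs, the twist of two punctures conjugates their entries by their product and fixes the other entries. Therefore
\begin{equation}\label{eq:lower}
\text{$T_{X_{>i}}$ acts trivially on $\Omega_i$, and $T_{X_i}$ preserves the quotient cover $C/G_i$.}
\end{equation}

\begin{lem}\label{lem:twist}
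\begin{enumerate}
\item If a simple closed curve has monodromy in $G_i$ for the cover $\omega$, then its Dehn twist fixes the image of $\omega$ in $\Omega_i$.
\item The natural map from $\Omega_0$ to the set of geometric components of the Hurwitz space of type $\n$ is bijective. In particular $h(\n)=O(1)$, and every Frobenius element has $h(\n)$ fixed points on $\Omega_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a reservoir $R$. Move a cluster across the curve to make its monodromy trivial. The twist about the new curve fixes the framed cover, and the two twists agree modulo $\Pi_R$. Now use \eqref{eq:embed}.

(2) Here $\Omega_0=\Omega/\Pi_R$ for every reservoir $R$. Two framings at $v$ with inertia $\tau_v$ differ by an element $m$ that centralizes $\tau_v$. Carry a cluster with monodromy $m$ around $v$. If $\tau_v\ne1$, then also carry it backwards around a point of $X$ whose entry has been made equal to $\tau_v$. The only effect is to change the framing at $v$ by $m$. So we may ignore the framings.

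By (1), the pure mapping class group acts trivially on $\Omega_0$. Two branch points of the same class can be given equal entries and then exchanged without changing the cover. So $\Omega_0$ is the set of orbits of the class-preserving mapping class group, which is the set of components. It is bounded by Lemma~\ref{lem:res}(2).
\end{proof}

\subsection{Twists within a Chief Factor}

From now on $1\le i\le k$, $N=G_i$ and $A=A_i$.

\begin{prop}\label{prop:nil}
The group $T_{X_i}$ acts on $\Omega_i$ through a nilpotent group of class at most $|G|$.
\end{prop}

\begin{proof}
By \eqref{eq:embed} it suffices to consider the class of one cover in $\Omega/\Pi_R$. By Lemma~\ref{lem:res}(3), we may first add as many packets to $R$ as we wish.

Let $L$ be a Sylow $\ell_i$-subgroup of $G_{i-1}$, let $c$ be its nilpotency class, and let $G^*$ be its normalizer in $G$. Since $G_{i-1}=NL$, the entries at $X_i$ are $N$-conjugate to elements of $L$, and we move them into $L$. By the Frattini argument $G=NG^*$. So we can enclose each finite puncture outside $X_i\cup R$, together with a cluster, in a disc whose boundary monodromy lies in $G^*$. Put the rest of $R$ in a disc around $\infty$. Let $\Sigma$ be the complement of these discs. Modulo $\Pi_R$, the group $T_{X_i}$ is represented by the twists of the points $X_i$ inside $\Sigma$.

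Choose a point on each boundary circle of $\Sigma$. Let $F$ be the fundamental group of $\Sigma\setminus X_i$ with these points identified. With suitable trivializations at these points, the cover over $\Sigma$ is a homomorphism $F\to G^*$. It maps the normal closure $M$ of the loops around $X_i$ into $L$. Hence it factors through $F/\gamma_{c+1}M$.

All braids act trivially on $F/M$. A twist of two points of $X_i$ conjugates the loops around them by an element of $M$. So it acts trivially on $M/\gamma_2M$, and hence on each $\gamma_jM/\gamma_{j+1}M$. By Kaloujnine's theorem, a group of automorphisms that acts trivially on the $c+1$ factors of a series of normal subgroups is nilpotent of class at most $c$. Thus $\gamma_{c+1}T_{X_i}$ fixes the cover over $\Sigma$ together with its boundary trivializations. It therefore fixes the whole framed cover.
\end{proof}

The next lemma spreads a nontrivial commutator over many different sets of branch points. Put $K=|G|^4$.

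\begin{lem}\label{lem:spread}
Let $Y=Y_1\sqcup\dots\sqcup Y_K\subseteq X_i$, and let $E\subseteq Y$ contain none of the $Y_j$. Let $1\le s\le|G|$, and let $\chi$ be a character of $\gamma_sT_Y$ that is trivial on $\gamma_{s+1}T_Y$ and occurs in $\C[\Omega_i]$. If $\chi$ is nontrivial on $\gamma_sT_{Y\setminus E}$, then it is nontrivial on
\[
\gamma_sT_Y\cap\bigcap_{j\in J}\Pi_{Y_j\setminus E}
\]
for some set $J$ of $s+1$ indices.
\end{lem}

\begin{proof}
Let $U$ be the complement of the punctures other than $Y$. The character $\chi$ occurs in $\C[O]$ for some $T_Y$-orbit $O$. So $\chi([t_1,\dots,t_s])$ is a multilinear function on $T_Y^{\rm ab}$, and it equals $1$ whenever one of the $t_a$ acts trivially on $O$.

By \eqref{eq:lower}, all elements of $O$ have the same quotient by $N$. This quotient attaches an inertia element $0\ne\iota(\tilde y)\in A$ to each lift $\tilde y\in\tilde U$ of a point of $Y$. As the lift varies, $\iota(\tilde y)$ runs over a full $G$-orbit, which generates $A$.

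Given lifts $\tilde y_1,\dots,\tilde y_p$ of distinct points, there is a disc in $U$ that contains exactly these points of $Y$ and has a lift containing all the $\tilde y_a$. It is obtained from a standard disc by dragging the points along loops. Its boundary twist has class $\sum_{a<b}t(\tilde y_a,\tilde y_b)$ in $T_Y^{\rm ab}$. By Lemma~\ref{lem:twist}(1), this twist acts trivially on $O$ if $\sum_a\iota(\tilde y_a)=0$.

Now let $\tilde x,\tilde y$ be given, and let $W$ be any set of $|A|^2$ further points of $Y$. At least $|A|$ of them have inertia in the same orbit. So we can complete $\tilde x,\tilde y$ to a family with $\sum\iota=0$ by using lifts of points of $W$. Thus, modulo elements that act trivially on $O$, the class $t(\tilde x,\tilde y)$ is a combination of classes of pairs in $W\cup\{x,y\}$ that meet $W$.

Choose twists $t_1,\dots,t_s$ of pairs in $Y\setminus E$ with $\chi([t_1,\dots,t_s])\ne1$. Choose sets $W_1,\dots,W_s\subseteq Y\setminus E$ of size $|A|^2$, with all their points in distinct parts $Y_j$ that are not met by these pairs. Rewrite each $t_a$ using $W_a$. By multilinearity $\chi([u_1,\dots,u_s])\neq1$ for some twists $u_a$, where $u_a$ involves a point of $W_a$. The twist $u_1$ meets two parts, and each further $u_a$ meets a new one. The commutator lies in $\Pi_y$ for every point $y$ involved, and the lemma follows.
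\end{proof}

\subsection{Fixed Points}

Let $\nu$ be the number of cycles of $\pi$.

\begin{prop}\label{prop:norm}
\begin{enumerate}
\item After freezing $X\setminus X_{\ge i}$, we have
\[
\|\C[\Omega_i]\|\le\exp\bigl(O(\nu+n/\sqrt{\log n})\bigr),
\]
and the same bound holds for $\C[\Omega_{i-1}]$.
\item For every cycle $P\subseteq X_i$ we have $S(\C[\Omega_i])\ll_{G,q}S(\C[\Omega_i/T_P])$.
\end{enumerate}
\end{prop}

\begin{proof}
Given the framed cover $C/N$, a shadow is a choice of one of at most $|G|$ local data at each puncture. An element $\sigma$ of degree one that fixes $C/N$ carries the data at $x$ to the data at $\pi x$. So a $\sigma$-fixed shadow is determined by $C/N$, by one datum for each cycle, and by the data at the rational points. By Lemma~\ref{lem:res}(2), it comes from $O(1)$ elements of $\Omega_i$.

(1) It remains to count the $\sigma$-fixed covers $C/N$. On covers that are unramified at $X_{\ge i}$, the element $\sigma$ acts as Frobenius. The fixed ones thus descend to $\Ff_q$, and Corollary~\ref{cor:mult} applies to them. This bounds the number of choices for $C/G_{i-1}$. Given $C/G_{i-1}$, there are at most $|A|^\nu$ choices for the inertia elements of $C/N$ at $X_i$.

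Two fixed covers for which all these choices agree define a fixed torsor under $(G/N)\times_{G/G_{i-1}}(G/N)$. Its quotient by the diagonal copy of $A$ is unramified at $X_{\ge i}$. This framed quotient and the first cover determine the second. So Corollary~\ref{cor:mult} applies once more. For $\Omega_{i-1}$ only the first application is needed.

(2) The elements of a $T_P$-orbit have the same quotient $C/N$, and the same shadow outside $P$. So each orbit contains $O(1)$ points fixed by a given Frobenius element.
\end{proof}

\section{Cancellation}\label{sec:cancel}

From now on all implied constants, including the rate in $o(n)$, are uniform in the permutations and in the frozen points. A sum over $\B(U,Y)(\Ff_q)$ is \textbf{negligible} if it is $O(q^{|Y|-\eta n})$ for some fixed $\eta>0$. Negligibility may be checked after freezing, and it survives adding $e^{o(n)}$ such sums.

\begin{lem}\label{lem:parseval}
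Let $M_0$ be a normal subgroup of a finite group $\langle M_0,\sigma\rangle$, and let $\Ll$ be a representation of the latter. Suppose that all conjugates of its traces on $M_0\sigma$ have absolute value at most $B$. On this coset,
\[
\tr_\Ll=\sum_Vc_V\tr_{\tilde V},
\]
where $V$ runs over the $\sigma$-stable irreducible constituents of $\Ll|_{M_0}$ and $\tilde V$ is an extension of $V$. We have $\sum|c_V|^2\le B^2$. At most $B^2$ of the $c_V$ are nonzero, and hence $\sum|c_V|\le B^2$.
\end{lem}

\begin{proof}
Isotypic components that are not stable contribute nothing, and $c_V$ is the trace of $\sigma$ on a multiplicity space. The functions $\tr_{\tilde V}$ are orthonormal on the coset. So $\sum|c_V|^2\le B^2$ holds in every complex embedding. The $c_V$ are algebraic integers, so the mean of $|c_V|^2$ over the embeddings is at least $1$ unless $c_V=0$.
\end{proof}

In particular, let $Z$ be an abelian subgroup of the geometric monodromy of a system $\Ll$, normal in the arithmetic monodromy. Applying the lemma with $M_0=Z$, we get
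\begin{equation}\label{eq:proj}
\Bigl\|\bigoplus_{\chi\in\Xi}\Ll_\chi\Bigr\|\le\|\Ll\|^2
\end{equation}
for every monodromy-invariant set $\Xi$ of characters of $Z$.

\begin{prop}\label{prop:cancel}
Fix $s\ge0$ and $\epsilon>0$. Let $Y=Y_0\sqcup\dots\sqcup Y_s$ with stable parts. Suppose that $Y$ has $O(n)$ points and $o(n/\log n)$ cycles, and that $U$ has $O(n)$ punctures. Let $\Ll$ be a system on $\B(U,Y)$ of rank $e^{O(n)}$ and norm $e^{o(n)}$ such that
\begin{enumerate}
\item[(a)] $\gamma_{s+1}T_Y$ acts trivially, and
\item[(b)] for every stable $E$ with $|E|\le\epsilon n$, the group $\bigcap_{j=0}^s\Pi_{Y_j\setminus E}$ has no nonzero invariants.
\end{enumerate}
Then $S(\Ll)$ is negligible.
\end{prop}

\begin{proof}
We may assume that $\B(U,Y)$ has a rational point. We argue by induction on $s$.

\emph{The case $s=0$.}
The cycles of length less than $\frac12\log_qn$ contain $O(\sqrt n)$ points. Freeze them, and keep the notation $Y$ for the rest. By (a), the geometric monodromy factors through $\pi_1(U)^Y$. By Lemma~\ref{lem:parseval}, it suffices to treat one Frobenius-stable irreducible constituent $V=\boxtimes_yV_y$. By (b), the stable set $Y^*$ of those $y$ with $V_y$ nontrivial has at least $\epsilon n/2$ points.

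Choose a point $y$ in each cycle $P$, and extend $V_y$ to a tame local system $V_P$ with finite monodromy on $U$ over $\Ff_{q^{|P|}}$. Tensor induction gives an extension of $V$. So, up to a constant of absolute value one, the sum to be estimated is
\[
\sum_{(\alpha_P)}\prod_P\tr(\mathrm{Frob}_{\alpha_P}\mid V_P),
\]
where the $\alpha_P$ are pairwise nonconjugate points of $U$ of degree exactly $|P|$. Since $\prod_P(\dim V_P)^{|P|}=e^{O(n)}$ and the cycles are long, $\prod_P\dim V_P=e^{o(n)}$.

Remove the condition of nonconjugacy by M\"obius inversion over the partitions of the set of cycles. The absolute values of the coefficients add up to $e^{o(n)}$, and each term factors over the blocks of its partition. A block $\{P\}$ with $P\subseteq Y^*$ contributes $O(nq^{|P|/2}\dim V_P)$, by Weil's theorem and the Euler characteristic formula for tame sheaves. A block with at least two cycles contributes at most $\prod_Pnq^{|P|/2}\dim V_P$, trivially. A block $\{P\}$ outside $Y^*$ contributes at most $q^{|P|}$. The sum is thus at most $e^{o(n)}q^{|Y|-|Y^*|/2}$.

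\emph{The induction step.}
Let $s\ge1$ and $Y'=Y\setminus Y_s$, and let $Z$ be the image of $\gamma_sT_{Y'}$. It is abelian by (a). By (a) and \eqref{eq:meridian}, it commutes with the image of $\Pi_{Y_s}$. So the characters of $Z$ form a finite \'etale cover of $\B(U,Y')$.

Write a point of $\B(U,Y)$ as $(a,b)$, where $a$ is its restriction to $Y'$. Its trace is $\sum_\chi\theta_\chi(a,b)$, where $\chi$ runs over the characters fixed by $\mathrm{Frob}_a$ and $\theta_\chi$ is the trace on $\Ll_\chi$. For fixed $a$, apply Lemma~\ref{lem:parseval} to the group generated by $Z$ and the image of $\Pi_{Y_s}$, in which $Z$ is central. It shows that $\theta_\chi(a,\cdot)$ vanishes identically for all but $\|\Ll\|^2$ characters. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|S(\Ll)|^2\le q^{|Y'|}\|\Ll\|^2\sum_{b,b^*}\ \sum_a\sum_\chi\theta_\chi(a,b)\overline{\theta_\chi(a,b^*)}.
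\end{equation}

Put $U'=U\setminus(b(Y_s)\cup b^*(Y_s))$. The inner double sum is $S(\Ll')$ for the system
\[
\Ll'=\bigoplus_\chi\Ll_\chi|_b\otimes(\Ll_\chi|_{b^*})^\vee
\]
on $\B(U',Y')$. An $s$-fold commutator of twists acts on both factors through the same element of $Z$, because this element depends only on the classes $t(\tilde x,\tilde y)$ with lifts taken in $\tilde U$. These elements generate $Z$. So $\Ll'$ is the space of invariants of $\gamma_sT_{Y'}$ in $\Ll|_b\otimes(\Ll|_{b^*})^\vee$. It satisfies (a) for $s-1$, and $\|\Ll'\|\le\|\Ll\|^2$.

Let $E_s=\{y\in Y_s:b(y)\in b^*(Y_s)\}$, a stable set. At most $e^{o(n)}q^{2|Y_s|-\epsilon n/2}$ pairs $(b,b^*)$ have $|E_s|>\epsilon n/2$, and for these we bound $S(\Ll')$ trivially. For the other pairs we verify (b) for $\Ll'$, with $\epsilon/2$ in place of $\epsilon$.

Let $E\subseteq Y'$ be stable with $|E|\le\epsilon n/2$. The group
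\[
D=\Pi_{Y_s\setminus E_s}\cap\bigcap_{j<s}\Pi_{Y_j\setminus E}
\]
has no invariants in $\Ll$. It consists of braids of $Y'$ in $U\setminus b(Y_s)$. Join the points of $b^*(Y_s)\setminus b(Y_s)$ to $\infty$ by disjoint arcs, and push these braids off the arcs. This lifts $D$ to the braid group of $Y'$ in $U'$. The lifted braids still become trivial when one of the sets $Y_j\setminus E$ is forgotten, or when the punctures $b(Y_s\setminus E_s)$ are filled in. So they lie in the group that appears in (b) for $\Ll'$, and they act trivially on $\Ll|_{b^*}$. They have no invariants in $\Ll|_b$, and hence none in $\Ll'$.

By induction $S(\Ll')$ is negligible for these pairs, and \eqref{eq:CS} completes the proof.
\end{proof}

\section{Set Count}\label{sec:count}

\subsection{One Chief Factor}

In this subsection we assume that $\nu\le n/(\log n)^{5/4}$.

\begin{lem}\label{lem:good}
Fix $\epsilon>0$. Let $Y=Y_1\sqcup\dots\sqcup Y_K\subseteq X_i$, with stable parts of size at least $\epsilon n$, and freeze $X\setminus Y$. Let $\Ll$ be a subsystem of $\C[\Omega_i]$ of norm $e^{o(n)}$ such that $\Ll^{\Pi_P}=0$ for every cycle $P\subseteq Y$. Then $S(\Ll)$ is negligible.
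\end{lem}

\begin{proof}
By Proposition~\ref{prop:nil}, $\gamma_{s+1}T_Y$ acts trivially for some $s\le|G|$. We use induction on $s$, for all $\epsilon$ simultaneously. The case $s=0$ is Proposition~\ref{prop:cancel}.

For $s\ge1$, decompose $\Ll$ under the abelian image of $\gamma_sT_Y$. Call a character \emph{thin} if it is trivial on $\gamma_sT_{Y\setminus E}$ for some stable $E$ with $|E|\le\epsilon n/2$. Order the stable sets, and group the thin characters according to the first such $E$. We get at most $2^\nu$ subsystems, each of norm $e^{o(n)}$ by \eqref{eq:proj}. On each of them, freeze $E$ and apply the induction hypothesis with $\epsilon/2$.

Let $\chi$ be a character that is not thin. For each stable $E$ with $|E|\le\epsilon n/2$, Lemma~\ref{lem:spread} provides a set $J$. A single $J$ works for all stable $E$ with $|E|\le2^{-K-1}\epsilon n$. Indeed, otherwise we could take the union of one counterexample for each $J$. Group these characters according to the first such $J$. On each of the resulting subsystems, freeze the parts outside $J$ and apply \eqref{eq:proj} and Proposition~\ref{prop:cancel}.
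\end{proof}

Fix $0<\epsilon<\delta/(10K)$. Call $\pi$ \textbf{good at $i$} if $X_i$ contains $K$ disjoint stable sets of size at least $\epsilon n$. If $\pi$ is not good at $i$, then
\begin{equation}\label{eq:bad}
\parbox{0.8\textwidth}{fewer than $K$ cycles of $X_i$ have length at least $\epsilon n$, and the other cycles contain fewer than $2K\epsilon n$ points.}
\end{equation}
In that case $X_i$ has a cycle of length at least $\epsilon n$.

\begin{prop}\label{prop:step}
If $\pi$ is good at $i$, then $S(\C[\Omega_i])-S(\C[\Omega_{i-1}])$ is negligible. In all cases
\[
S(\C[\Omega_i])\le C_3\,S(\C[\Omega_{i-1}])+O(q^{n-\eta n}),
\]
where $C_3$ depends only on $G$ and $q$.
\end{prop}

\begin{proof}
In the good case put $\Omega'=\Omega_i$. Otherwise put $\Omega'=\Omega_i/T_{P_0}$, where $P_0\subseteq X_i$ is a cycle of length at least $\epsilon n$. By \eqref{eq:lower}, $\Omega'$ still maps onto $\Omega_{i-1}$. Let $\Ll$ be the orthogonal complement of $\C[\Omega_{i-1}]$ in $\C[\Omega']$. In view of Proposition~\ref{prop:norm}(2), it suffices to show that $S(\Ll)$ is negligible.

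Freeze $X\setminus X_{\ge i}$. Then $\|\Ll\|=e^{o(n)}$ by Proposition~\ref{prop:norm}(1). The projectors onto the invariants of the normal subgroups $\Pi_P$ commute, where $P$ runs over the cycles of $X_{\ge i}$. So $\Ll=\bigoplus_R\Ll_R$, summed over the stable sets $R\subseteq X_{\ge i}$, where $\Pi_P$ acts on $\Ll_R$ trivially if $P\subseteq R$ and without invariants otherwise. There are at most $2^\nu$ summands, each of norm at most $2^\nu\|\Ll\|$.

If $\Ll_R\ne0$, then $R$ is not a reservoir of level $i-1$, by \eqref{eq:inv}. Since $R$ is stable, this means that $|R\cap X_j|=O(1)$ for some $j\ge i$. There are three cases.
\begin{itemize}
\item If $j>i$, freeze everything except $X_j\setminus R$. By \eqref{eq:lower}, Proposition~\ref{prop:cancel} applies with $s=0$.
\item If $j=i$ and $\pi$ is good at $i$, remove $R$ from the $K$ stable sets and apply Lemma~\ref{lem:good}.
\item If $j=i$ and $\pi$ is not good at $i$, then $P_0\not\subseteq R$, and $T_{P_0}$ acts trivially. Freeze everything except $P_0$ and apply Proposition~\ref{prop:cancel} with $s=0$.\qedhere
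\end{itemize}
\end{proof}

\subsection{Branch Loci}

\begin{lem}\label{lem:conf}
There is a constant $\kappa_0>0$, depending only on $G$ and $q$, such that
\[
\mathbb E_\pi|\B(U_0,X)(\Ff_q)|\sim\kappa_0q^{|X|}\qquad\text{and}\qquad|\F_\n|\sim\kappa_0(1+r/q)^{q+1}q^n.
\]
\end{lem}

\begin{proof}
The first expression counts the branch loci in $U_0$ of type $(|X(c)|)_c$. Introduce a variable $u_o$ for each Frobenius orbit $o$ of nontrivial classes. The generating series of these counts is
\[
\prod_{v}\Bigl(1+\sum_{o:\ |o|\text{ divides }\deg v}|o|\,u_o^{\deg v}\Bigr),
\]
where $v$ runs over the closed points of $U_0$. Compare it with the zeta functions of $U_0$ over the fields $\Ff_{q^{|o|}}$. It equals $\prod_o(1-(qu_o)^{|o|})^{-1}$ times a power series in the $u_o^{|o|}$ that converges absolutely for $|u_o|<q^{-1/2}$. This series has a positive value $\kappa_0$ at $u_o=1/q$. The first formula follows, since all the $|X(c)|$ tend to infinity. A rational point is either unramified or carries one of $r$ classes, which gives the second.
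\end{proof}

\subsection{Computing $N(\lambda)$}

\begin{prop}\label{prop:final}
For every $\lambda=(\tau_v,f_v)_v$, as $n\to\infty$ through $\delta$-balanced types,
\[
N(\lambda)=\bigl(h(\n)\kappa_0+o(1)\bigr)\,q^{\,n-\#\{v\,:\,\tau_v\ne1\}}.
\]
\end{prop}

\begin{proof}
We split the average \eqref{eq:param} into three ranges. For an orbit $o$ of classes and $c\in o$, the cycles of $\pi$ above $o$ correspond to those of $\pi^{|o|}$ on $X(c)$. The latter are independent uniformly random permutations.

For a uniform permutation of $m$ letters, the mean of $z^{\#\text{cycles}}$ is $\binom{m+z-1}{m}$. Taking $z=\lceil\sqrt n\,\rceil$ gives
\[
\Prob\bigl(\nu>n/(\log n)^{5/4}\bigr)\le\exp\bigl(-\tfrac13n/(\log n)^{1/4}\bigr)
\]
for large $n$. By Corollary~\ref{cor:mult}, these $\pi$ contribute $o(q^n)$. We discard them.

Next we bound the probability that $\pi$ is not good at $i$. By \eqref{eq:bad}, the underlying uniform permutation then has cycles of lengths $l_1\ge\dots\ge l_j\gg\epsilon n$ with $j<K$, which cover all but $O(\epsilon n)$ letters. Cycles of given lengths occur with probability at most $1/(l_1\cdots l_j)$. We have $l_1\gg n$, and $l_1$ takes $O(\epsilon n)$ values once the other lengths are fixed. So the probability is $O(\epsilon\log^K(1/\epsilon))$. For these $\pi$, Proposition~\ref{prop:step} and Lemma~\ref{lem:twist}(2) give
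\[
S(\C[\Omega])\le\bigl(C_3^kh(\n)+o(1)\bigr)q^n\ll q^n,
\]
with a constant independent of $\epsilon$ once $n$ is large.

Finally, if $\pi$ is good at every $i$, the same two results give
\[
S(\C[\Omega])=S(\C[\Omega_0])+o(q^n)=h(\n)\,|\B(U_0,X)(\Ff_q)|+o(q^n).
\]
Altogether,
\[
N(\lambda)=h(\n)\,\mathbb E_\pi|\B(U_0,X)(\Ff_q)|+O\bigl(\epsilon\log^K(1/\epsilon)\,q^n\bigr)+o(q^n).
\]
Apply Lemma~\ref{lem:conf}, let $n\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The automorphism group of a cover in $\Hh_{\n,G}$ is $Z(G)$, and it acts freely on the framings. So each cover gives $|G|^{q+1}/|Z(G)|$ framed covers.

Give a pair $(\tau,f)$ with $f\tau f^{-1}=\tau^q$ the weight $1$ if $\tau=1$, and the weight $1/q$ otherwise. Each class $c$ with $c^q=c$ accounts for exactly $|G|$ pairs. So the total weight is $|G|(1+r/q)$. By Proposition~\ref{prop:final},
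\[
|\Hh_{\n,G}|=\frac{|Z(G)|}{|G|^{q+1}}\sum_\lambda N(\lambda)=\bigl(h(\n)|Z(G)|+o(1)\bigr)\,\kappa_0(1+r/q)^{q+1}q^n.
\]
By Lemma~\ref{lem:conf}, this is \eqref{eq:count}.

Suppose that $h(\n)\ne0$, and choose the cover and its framings uniformly. By Proposition~\ref{prop:final}, the $q+1$ pairs $(\tau_v,f_v)$ are asymptotically independent, and each is distributed in proportion to its weight.

The inertia group at $v$ is $\langle\tau_v\rangle$ and the decomposition group is $\langle\tau_v,f_v\rangle$. So the fiber over $v$ has $|G|/\ord\tau_v$ rational points if $f_v\in\langle\tau_v\rangle$, and none otherwise. The value $|G|$ comes only from the pair $(1,1)$. For $e>1$, the value $|G|/e$ requires $\tau_v^{q-1}=1$, that is, $e\mid q-1$. It then comes from $e\,m_e$ pairs, each of weight $1/q$. Dividing by $|G|(1+r/q)$ gives the law of $\xi_j$, and \eqref{eq:law} follows.
\qed

\end{document}
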